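\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{dfn}{\begin{trivlist}\item[]{\bf Definition}\em }{\end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}
\newenvironment{exm}{\begin{trivlist}\item[]{\bf Example} }{\end{trivlist}}

\newcommand{\im}{\mathrm{Im}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{_{\mathrm{top}}}

\begin{document}

\title{The deformed Hermitian-Yang-Mills equation\\ on hyperk{\"a}hler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The deformed Hermitian-Yang-Mills equation asks for a form of constant phase in a given $(1,1)$-class. Beyond surfaces, its general existence theory covers only the extreme phases, where the equation is convex. We solve the existence problem in every phase on every compact hyperk{\"a}hler manifold. In the irreducible case, with K{\"a}hler form $\omega$ and Beauville-Bogomolov form $q$, a class $a$ contains a solution if and only if $2q(a,\omega)a+(q(\omega)-q(a))\omega$ is a K{\"a}hler class. The obstruction comes from the $S^2\times S^2$-family of pure spinors of Glover and Sawon. We also find a class that satisfies all of the Collins-Jacob-Yau inequalities but contains no solution of any phase.
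\end{abstract}

\section{Introduction}

Mirror symmetry exchanges special Lagrangian sections of a torus fibration with line bundles whose curvature solves the {\em deformed Hermitian-Yang-Mills\/} (dHYM) equation. The equation was derived by Mari{\~n}o et al.~\cite{mmms00} and by Leung, Yau, and Zaslow~\cite{lyz00}. On a compact K{\"a}hler manifold $(X,\omega)$ of complex dimension $m$, it asks for a closed real $(1,1)$-form $F$ in a given class such that $(F+i\omega)^m/\omega^m$ has constant argument. This argument has a natural lift $\Theta\in(0,m\pi)$, called the {\em phase\/}. The basic problem is to decide which classes contain a solution.

Jacob and Yau~\cite{jy17} solved the problem for surfaces. In higher dimensions, Collins, Jacob, and Yau~\cite{cjy20} proposed a numerical criterion for {\em supercritical\/} phases, meaning $\Theta<\pi$ up to the sign of $F$. Chen~\cite{chen21} proved a version of it, and Chu, Lee, and Takahashi~\cite{clt24} proved it for projective manifolds. Fu, Yau, and Zhang~\cite{fyz25} have reached the critical value $\Theta=\pi$. This leaves the {\em subcritical\/} range $\pi<\Theta<(m-1)\pi$, which contains most phases when $m$ is large. There the level sets of the operator are not convex, and the real analogue of the equation has singular solutions~\cite{nv10}. The existence results known to us in this range are either perturbative or rely on a large symmetry group, as in Jacob and Sheu~\cite{js22} and Correa~\cite{correa23}.

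In this paper we solve the problem, in all phases and all dimensions, when $\omega$ is the K{\"a}hler form of a hyperk{\"a}hler metric. The essential case is that of an irreducible manifold, with Beauville-Bogomolov form $q$. Our main theorem says that a class $a$ contains a solution precisely when
$$2q(a,\omega)a+(q(\omega)-q(a))\omega$$
is a K{\"a}hler class, a condition that can be tested on rational curves alone. The solution is then either harmonic or a linear combination of $\omega$ and a second Ricci-flat K{\"a}hler form. Irreducible hyperk{\"a}hler manifolds have no continuous symmetries, and every phase occurs on each of them.

The main point is to show that there are no other solutions. For this we use an idea of Glover and Sawon~\cite{gs13}. They let two complex structures move independently in the twistor sphere, and wrote down closed pure spinors $\Phi_{\alpha,\beta}$ that depend holomorphically on the resulting point of $S^2\times S^2$. One member of their family is $e^{i\omega}$, the form that defines the dHYM equation. Differentiating the family there, once along each sphere, gives a second closed form. When both forms are paired with $e^F$, the second is bounded pointwise by a fixed multiple of the first, and for a solution the cohomology ring forces equality. The eigenvalues of $F$ must then split into pairs, each obeying the equation for a surface. In the same way, Verbitsky~\cite{verbitsky95} used equality in Wirtinger's inequality to show that certain subvarieties are trianalytic. The use of pure spinors as calibrations is due to Koerber~\cite{koerber05} and to Martucci and Smyth~\cite{ms05}.

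The inequalities of Collins, Jacob, and Yau make sense for any class. Zhang~\cite{zhang23} showed that they need not produce a supercritical solution. We give an example in which they hold and there is no solution of any phase. Note that our results concern the hyperk{\"a}hler metric only. We do not settle the subcritical problem for other K{\"a}hler metrics, or for holonomy $\mathrm{SU}(m)$ with $m\geq 3$.

Section~2 reviews the dHYM equation, and Section~3 reviews hyperk{\"a}hler manifolds and their pure spinors. In Section~4 we compute the periods of the pure spinors, deduce the pairing of the eigenvalues, and prove the main theorem. We finish with examples, and with singular solutions in the classes that have no smooth one.

\vspace*{3mm}
Conventions: Manifolds are connected. We often omit wedge symbols and use the same letter for a closed form and its class. Many authors define the phase using $\arctan$ rather than $\mathrm{arccot}$; their phase is $m\pi/2-\Theta$.

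\section{The deformed Hermitian-Yang-Mills equation}

Fix a compact K{\"a}hler manifold $(X,\omega_X)$ of complex dimension $m$, and let $F$ be a real $(1,1)$-form. At any point there is a unitary coframe $\eps_1,\ldots,\eps_m$ in which
\begin{equation}
\label{frame}
\omega_X=\sum_je_j,\qquad F=\sum_j\lambda_je_j,\qquad\mbox{where }e_j:=\frac{i}{2}\eps_j\wedge\bar{\eps}_j.
\end{equation}
We write $\lambda_j=\cot\theta_j$ with $\theta_j\in(0,\pi)$, so that $\theta_j$ is the argument of $\lambda_j+i$.

\begin{dfn}
The phase of $F$ is the function $\Theta(F):=\theta_1+\ldots+\theta_m$. A solution of the dHYM equation is a smooth closed real $(1,1)$-form of constant phase.
\end{dfn}

The top degree component of $e^{F+i\omega_X}$ is
$$[e^{F+i\omega_X}]\tp=\prod_j(\lambda_j+i)\,e_1\cdots e_m.$$
It vanishes nowhere, and its argument is $\Theta(F)$. The following uniqueness statement is due to Jacob and Yau~\cite{jy17}.

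\begin{lem}
\label{unique}
A class $a\in\HH^{1,1}(X,\mathbb{R})$ contains at most one solution.
\end{lem}

\begin{prf}
Let $F$ and $F+i\partial\bar{\partial}u$ be solutions. The derivative of $\Theta$ at a Hermitian matrix $\Lambda$ is $\dot{\Lambda}\mapsto-\mathrm{tr}((1+\Lambda^2)^{-1}\dot{\Lambda})$. Integrating along the segment between the two forms, we see that the difference of their phases is $Lu$, where $L$ is a linear second order elliptic operator with no zeroth order term. This difference is constant, and evaluating at the extrema of $u$ shows that it is zero. The strong maximum principle now makes $u$ constant.
\end{prf}

\begin{dfn}
For an irreducible subvariety $V\subset X$ of dimension $k$, set $Z_V:=\int_V(a+i\omega_X)^k$. The class $a$ satisfies the Collins-Jacob-Yau inequalities if $\im(Z_X\bar{Z}_V)>0$ for every $V\neq X$, including points.
\end{dfn}

These inequalities hold whenever $a$ contains a solution with $\Theta<\pi$; see~\cite{cjy20}. We will also need a simple test for positivity.

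\begin{lem}
\label{positive}
Let $\chi$ be a smooth closed real $(1,1)$-form on $X$ that is non-degenerate at every point. If its class contains a closed positive current, then $\chi$ is a K{\"a}hler form.
\end{lem}

\begin{prf}
Write the current as $\chi+i\partial\bar{\partial}u$ with $u$ quasi-plurisubharmonic. Being upper semi-continuous, $u$ attains its maximum at some point $p$. Near $p$ we have $\chi=i\partial\bar{\partial}f$ with $f$ smooth and $f+u$ plurisubharmonic. Averaging over a small circle about $p$ in any complex line gives
$$f(p)+u(p)\leq\mathrm{average}(f+u)\leq\mathrm{average}(f)+u(p).$$
Taylor's formula then shows that $\chi\geq 0$ at $p$. Since $\chi$ is everywhere non-degenerate, it is positive definite at $p$ and its signature is constant.
\end{prf}

\section{Hyperk{\"a}hler manifolds and their pure spinors}

Throughout, $M$ is a compact hyperk{\"a}hler manifold of real dimension $4n$, with complex structures $I$, $J$, $K$ and K{\"a}hler forms $\omega_I$, $\omega_J$, $\omega_K$. We assume that $M$ is {\em irreducible\/}, i.e., simply connected with holonomy $\mathrm{Sp}(n)$. We regard it as a complex manifold using $I$, and put
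$$\omega:=\omega_I\qquad\mbox{and}\qquad\sigma:=\omega_J+i\omega_K.$$
In a suitable unitary coframe, $\sigma=\eps_1\eps_2+\ldots+\eps_{2n-1}\eps_{2n}$.

The facts that we need are collected in the next theorem. The first two parts are due to Beauville~\cite{beauville83}, Fujiki~\cite{fujiki87}, and Yau~\cite{yau78}, the third to Huybrechts~\cite{huybrechts99}, and the fourth to Huybrechts~\cite{huybrechts03} and Boucksom~\cite{boucksom01}.

\begin{thm}
\label{facts}
There are an integral quadratic form $q$ on $\HH^2(M,\mathbb{Z})$, of signature $(3,b_2-3)$, and a constant $c>0$ with the following properties.
\begin{enumerate}
\item We have $\int_Me^{\xi}=c\,q(\xi)^n$ for all $\xi\in\HH^2(M,\mathbb{C})$.
\item Every holomorphic two-form is a multiple of $\sigma$. Every K{\"a}hler class contains a unique Ricci-flat K{\"a}hler form, whose metric is hyperk{\"a}hler. The three K{\"a}hler classes of such a metric are $q$-orthogonal and have the same positive square. For each of its three complex structures, $\HH^{1,1}$ is the orthogonal complement of the other two K{\"a}hler classes.
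\item Every class in the positive cone
$$\mathcal{C}:=\{\xi\in\HH^{1,1}(M,\mathbb{R})\,|\,q(\xi)>0,\ q(\xi,\omega)>0\}$$
contains a closed positive current.
\item A class in $\mathcal{C}$ is K{\"a}hler if and only if it has positive degree on every rational curve.
\end{enumerate}
\end{thm}

In particular $q(\sigma)=0$ and $q(\sigma,\bar{\sigma})=2q(\omega)$, while $q$ has signature $(1,b_2-3)$ on $\HH^{1,1}(M,\mathbb{R})$.

The complex structures compatible with the metric form a twistor sphere $\mathbb{CP}^1$, with holomorphic two-forms $\sigma-2\eta\omega-\eta^2\bar{\sigma}$. A pair $(\alpha,\beta)$ of points of this sphere determines a generalized complex structure on $M$, and Glover and Sawon~\cite{gs13} showed that it has the pure spinor
$$\Phi_{\alpha,\beta}=i^n(\alpha-\beta)^n\exp\left(\frac{\sigma-(\alpha+\beta)\omega-\alpha\beta\bar{\sigma}}{i(\alpha-\beta)}\right).$$
We will work near $(\alpha,\beta)=(\infty,0)$, in the coordinates $s=1/\alpha$ and $t=\beta$.

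\begin{dfn}
For $st\neq 1$, let $\Psi_{s,t}$ be the rescaling $(-is)^n\Phi_{1/s,t}$, that is,
$$\Psi_{s,t}:=(1-st)^n\exp\left(\frac{i(1+st)\omega-is\sigma+it\bar{\sigma}}{1-st}\right).$$
\end{dfn}

Modulo $s^2$ and $t^2$, the exponent is $i\omega-is\sigma+it\bar{\sigma}+2ist\omega$. Therefore
\begin{equation}
\label{Xi}
\Psi_{0,0}=e^{i\omega}\qquad\mbox{and}\qquad\left.\frac{\partial^2\Psi_{s,t}}{\partial s\,\partial t}\right|_{s=t=0}=-e^{i\omega}\,\Xi,\qquad\mbox{where }\Xi:=n-2i\omega-\sigma\bar{\sigma}.
\end{equation}

\section{Solutions on hyperk{\"a}hler manifolds}

Fix a class $a\in\HH^{1,1}(M,\mathbb{R})$. We will compare the two forms in~(\ref{Xi}), first in cohomology and then pointwise.

\subsection{Periods of the pure spinors}

Put $z:=a+i\omega$ and
$$Q:=q(z)=q(a)-q(\omega)+2iq(a,\omega).$$
If $Q$ is real then $q(a,\omega)=0$, so $q(a)\leq 0$ and $Q<0$. Thus $Q$ never lies in $[0,\infty)$.

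\begin{dfn}
The angle of $a$ is $\psi:=\arg Q\in(0,2\pi)$. The companion class of $a$ is
$$\kappa:=(\sin\psi)a-(\cos\psi)\omega=\frac{2q(a,\omega)a+(q(\omega)-q(a))\omega}{|Q|}.$$
\end{dfn}

\begin{lem}
\label{companion}
The companion class lies in $\mathcal{C}$ and satisfies $q(\kappa)=q(\omega)$. Conversely, let $\kappa\in\mathcal{C}$ satisfy $q(\kappa)=q(\omega)$, and let $\psi\in(0,2\pi)$ be different from $\pi$. Then $a=(\kappa+(\cos\psi)\omega)/\sin\psi$ has angle $\psi$ and companion class $\kappa$.
\end{lem}

\begin{prf}
We have $2i\kappa=e^{i\psi}\bar{z}-e^{-i\psi}z$ and $e^{2i\psi}\bar{Q}=Q$. Hence
$$-4q(\kappa)=Q+\bar{Q}-2q(z,\bar{z})=q(z-\bar{z})=-4q(\omega).$$
The signature of $q$ on $\HH^{1,1}$ gives $q(a,\omega)^2\geq q(a)q(\omega)$, so
$$|Q|\,q(\kappa,\omega)=2q(a,\omega)^2-q(a)q(\omega)+q(\omega)^2>0.$$
For the converse, $z=(\kappa+e^{i\psi}\omega)/\sin\psi$ and so
$$Q=2e^{i\psi}\,\frac{q(\kappa,\omega)+(\cos\psi)q(\omega)}{\sin^2\psi}.$$
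The fraction is positive, because $q(\kappa,\omega)\geq\sqrt{q(\kappa)q(\omega)}=q(\omega)$.
\end{prf}

\begin{lem}
\label{periods}
The periods of the pure spinors are
$$\int_Me^a\,\Psi_{s,t}=c\,(Q-st\bar{Q})^n.$$
Consequently
$$\int_Me^{a+i\omega}\,\Xi=ne^{-2i\psi}\int_Me^{a+i\omega}.$$
\end{lem}

\begin{prf}
We can write $e^a\Psi_{s,t}=(1-st)^n\exp(\xi/(1-st))$, where
$$\xi:=z-st\bar{z}-is\sigma+it\bar{\sigma}.$$
Using $q(z,\bar{z})=q(a)+q(\omega)$ and $q(\sigma,\bar{\sigma})=2q(\omega)$, we compute
\begin{eqnarray*}
q(\xi) & = & Q-2st\,q(z,\bar{z})+s^2t^2\bar{Q}+4st\,q(\omega) \\
 & = & Q-st(Q+\bar{Q})+s^2t^2\bar{Q} \\
 & = & (1-st)(Q-st\bar{Q}).
\end{eqnarray*}
Theorem~\ref{facts}(1) gives the first formula, as the powers of $1-st$ cancel. By~(\ref{Xi}), the two integrals in the second formula are then $cnQ^{n-1}\bar{Q}$ and $cQ^n$.
\end{prf}

\begin{rmk}
The companion class can be read off from these periods. Suppose that $\psi\neq\pi$. The periods vanish along the conic $st=e^{2i\psi}$, which we parametrize by $s=-e^{i\psi}/\eta$ and $t=-e^{i\psi}\eta$. There $\xi$ is a multiple of $\sigma-2\eta\kappa-\eta^2\bar{\sigma}$. These would be the holomorphic two-forms of the twistor family of a second metric, with K{\"a}hler class $\kappa$. We will see that a solution exists exactly when that metric does.
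\end{rmk}

\subsection{Pairing of the eigenvalues}

So that we can treat reducible manifolds later, let $X=M\times Y$ and $\omega_X=\omega+\omega_Y$, where $(Y,\omega_Y)$ is any compact K{\"a}hler manifold, possibly a point. We pull back $\omega$, $\sigma$, and $\Xi$ to $X$. In a unitary coframe for $\omega_X$, write
$$\sigma=\sum_{j<k}S_{jk}\,\eps_j\eps_k\qquad\mbox{and}\qquad\omega=\frac{i}{2}\sum_{j,k}h_{jk}\,\eps_j\bar{\eps}_k,$$
with $S$ skew-symmetric. The matrix $h$ represents the orthogonal projection onto $TM$.

We claim that $h=SS^*$. This is clear when $\sigma=\eps_1\eps_2+\ldots+\eps_{2n-1}\eps_{2n}$. A unitary change of coframe $G$ replaces $S$ by $G^tSG$ and $h$ by $G^th\bar{G}$, which preserves the relation. In particular,
\begin{equation}
\label{sums}
\sum_k|S_{jk}|^2=h_{jj}\qquad\mbox{and}\qquad\sum_{j<k}|S_{jk}|^2=n.
\end{equation}

\begin{lem}
\label{pointwise}
For any real $(1,1)$-form $F$ on $X$, in a coframe satisfying~(\ref{frame}) we have
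$$[e^{F+i\omega_X}\,\Xi]\tp=\Big(\sum_{j<k}|S_{jk}|^2e^{-2i(\theta_j+\theta_k)}\Big)[e^{F+i\omega_X}]\tp.$$
\end{lem}

\begin{prf}
Put $z_j:=\lambda_j+i$, so that $e^{F+i\omega_X}=\prod_j(1+z_je_j)$. Only those terms of $\Xi$ that are products of the $e_j$ contribute in top degree. In $\omega$ these are $\sum_jh_{jj}e_j$. In $\sigma\bar{\sigma}$ they are $4\sum_{j<k}|S_{jk}|^2e_je_k$, because $\eps_j\eps_k\bar{\eps}_j\bar{\eps}_k=4e_je_k$. By~(\ref{sums}), the ratio of the two top degree forms is therefore
$$n-2i\sum_j\frac{h_{jj}}{z_j}-4\sum_{j<k}\frac{|S_{jk}|^2}{z_jz_k}=\sum_{j<k}|S_{jk}|^2\left(1-\frac{2i}{z_j}\right)\left(1-\frac{2i}{z_k}\right).$$
Finally, $1-2i/z_j=\bar{z}_j/z_j=e^{-2i\theta_j}$.
\end{prf}

The pointwise ratio thus has modulus at most $n$, whereas the ratio of the integrals has modulus exactly $n$. This leaves no freedom when the phase is constant.

\begin{prp}
\label{pairing}
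Let $F$ be a solution on $X=M\times Y$ whose class restricts to $a$ on $M$. Then at every point, in any coframe satisfying~(\ref{frame}),
$$\theta_j+\theta_k\equiv\psi\pmod{\pi}\qquad\mbox{whenever }S_{jk}\neq 0.$$
Moreover, $F$ is the sum of a solution on $M$ and a solution on $Y$.
\end{prp}

\begin{prf}
Because the phase is constant, $\int_Xe^{F+i\omega_X}$ is non-zero and
$$\nu:=[e^{F+i\omega_X}]\tp\Big/\int_Xe^{F+i\omega_X}$$
is a positive volume form of total mass one. Since $b_1(M)=0$, the class of $F$ is the sum of $a$ and a class from $Y$. Lemmas~\ref{periods} and~\ref{pointwise} therefore give
$$\int_X\sum_{j<k}|S_{jk}|^2e^{-2i(\theta_j+\theta_k)}\,\nu=\frac{\int_Me^{a+i\omega}\,\Xi}{\int_Me^{a+i\omega}}=ne^{-2i\psi}.$$
We multiply by $e^{2i\psi}$, subtract the result from $n=\sum_{j<k}|S_{jk}|^2$, and take real parts. This yields
$$\int_X\sum_{j<k}|S_{jk}|^2\sin^2(\theta_j+\theta_k-\psi)\,\nu=0.$$
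The sum is non-negative, and by Lemma~\ref{pointwise} it is a smooth function independent of the coframe. So it vanishes identically, which is the first statement.

In terms of the unitary matrix $U:=\mathrm{diag}(e^{-2i\theta_j})$, we have shown that $USU=e^{-2i\psi}S$. Hence
$$UhU^*=(USU)(USU)^*=SS^*=h.$$
The map $\theta\mapsto e^{-2i\theta}$ is injective on $(0,\pi)$, so $\mathrm{diag}(\lambda_j)$ also commutes with the projection $h$. This means that $F$ has no component in $T^*M\otimes T^*Y$. As $F$ is closed, its two remaining components are pulled back from closed forms on $M$ and $Y$. Their phases are functions on different factors with constant sum, so both are constant.
\end{prf}

\subsection{Construction}

Solutions will be built from two hyperk{\"a}hler metrics that share a holomorphic two-form. The algebraic relation between such metrics is standard.

\begin{dfn}
A positive $(1,1)$-form $\chi$ is compatible with $\sigma$ if the matrix of $\sigma$ in a $\chi$-unitary coframe is unitary.
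\end{dfn}

For instance, $\omega$ is compatible with $\sigma$.

\begin{lem}
\label{two_metrics}
A Ricci-flat K{\"a}hler form $\chi$ with $2q(\chi)=q(\sigma,\bar{\sigma})$ is compatible with $\sigma$. At any point where a positive form $\chi$ is compatible with $\sigma$, and for any $\tau\in(0,2\pi)$ other than $\pi$, the form
$$F=\frac{\chi+(\cos\tau)\omega}{\sin\tau}$$
has phase $n\tau$ with respect to $\omega$.
\end{lem}

\begin{prf}
By Theorem~\ref{facts}(2), a Ricci-flat K{\"a}hler form $\chi$ belongs to a hyperk{\"a}hler structure whose holomorphic two-form is $r\sigma$ for some $r\in\mathbb{C}$. Then $\chi$ is compatible with $r\sigma$, and $2q(\chi)=|r|^2q(\sigma,\bar{\sigma})$. Our hypothesis gives $|r|=1$, proving the first statement.

For the second, choose an $\omega$-unitary coframe with $\chi=\sum_j\mu_je_j$, and let $D:=\mathrm{diag}(\mu_j)$. Both $S$ and $D^{-1/2}SD^{-1/2}$ are unitary, so $SD^{-1}S^{-1}=D$. Thus the list of the $\mu_j$, with multiplicities, is invariant under $\mu\mapsto\mu^{-1}$. An eigenvalue $\mu$ of $\chi$ gives an eigenvalue $\lambda=\cot\theta(\mu)$ of $F$ with $\lambda+i=(\mu+e^{i\tau})/\sin\tau$. Now
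$$(\mu+e^{i\tau})(\mu^{-1}+e^{i\tau})=e^{i\tau}(\mu+\mu^{-1}+2\cos\tau),$$
and the last factor is positive. So $\theta(\mu)+\theta(\mu^{-1})$ agrees with $\tau$ modulo $2\pi$. Both numbers lie in $(0,2\pi)$, so they are equal. Summing over the $2n$ eigenvalues gives $2\Theta(F)=2n\tau$.
\end{prf}

\begin{thm}
\label{main}
Let $M$ be a compact irreducible hyperk{\"a}hler manifold of real dimension $4n$. Let $a\in\HH^{1,1}(M,\mathbb{R})$ have angle $\psi$ and companion class $\kappa$. The following are equivalent:
\begin{enumerate}
\item $a$ contains a solution of the dHYM equation with respect to $\omega$,
\item $\kappa$ is a K{\"a}hler class,
\item $\im(Q\bar{Z}_C)>0$ for every rational curve $C\subset M$.
\end{enumerate}
The solution is then unique and has phase $n\psi$. If $q(a,\omega)=0$ it is the harmonic representative of $a$. Otherwise it is
$$F=\frac{\chi+(\cos\psi)\omega}{\sin\psi},$$
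where $\chi$ is the Ricci-flat K{\"a}hler form in $\kappa$.
\end{thm}

\begin{prf}
We have $\im(Q\bar{Z}_C)=|Q|\int_C\kappa$, and $\kappa\in\mathcal{C}$ by Lemma~\ref{companion}. So (2) and (3) are equivalent by Theorem~\ref{facts}(4).

Suppose that $F$ is a solution in $a$. The closed form $\chi:=(\sin\psi)F-(\cos\psi)\omega$ represents $\kappa$, and its eigenvalues are
$$\mu_j=\sin\psi\cot\theta_j-\cos\psi=\frac{\sin(\psi-\theta_j)}{\sin\theta_j}.$$
The matrix $S$ is invertible, so for each $j$ there is a $k$ with $S_{jk}\neq 0$. Proposition~\ref{pairing}, with $Y$ a point, gives $\sin(\psi-\theta_j)=\pm\sin\theta_k\neq 0$. Thus $\chi$ is non-degenerate everywhere. Its class contains a closed positive current by Theorem~\ref{facts}(3), so $\chi$ is a K{\"a}hler form by Lemma~\ref{positive}. This shows that (1) implies (2).

Now suppose that $\kappa$ is K{\"a}hler. If $q(a,\omega)\neq 0$ then $\psi\neq\pi$. Since $q(\kappa)=q(\omega)$, Lemma~\ref{two_metrics} applies to the Ricci-flat form $\chi$ in $\kappa$. The stated form $F$ therefore has constant phase $n\psi$, and it represents $a$.

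If $q(a,\omega)=0$ then $\psi=\pi$, and we let $F$ be the harmonic representative of $a$. The class $a$ is orthogonal to $\omega_I$ and $\omega_K$, so it is of type $(1,1)$ for $J$. The metric is K{\"a}hler for $J$, so the harmonic form $F$ is also of type $(1,1)$ for $J$; cf.\ Verbitsky~\cite{verbitsky95}. Thus $J$ preserves $F$ and sends $\omega$ to $-\omega$. It follows that the list of the $\lambda_j$ is invariant under $\lambda\mapsto-\lambda$, and so $\Theta(F)=n\pi$. Uniqueness is Lemma~\ref{unique}.
\end{prf}

An arbitrary compact hyperk{\"a}hler manifold $X$ has a finite Galois cover that splits, isometrically and holomorphically, as $M_0\times M_1\times\ldots\times M_r$. Here $M_0$ is a flat torus and the other factors are irreducible~\cite{beauville83}. A class $a\in\HH^{1,1}(X,\mathbb{R})$ pulls back to a sum of classes $a_l$ on the factors.

\begin{thm}
\label{general}
A class $a$ on a compact hyperk{\"a}hler manifold $X$ contains a solution of the dHYM equation if and only if the companion class of $a_l$ is K{\"a}hler on $M_l$ for $l=1,\ldots,r$.
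\end{thm}

\begin{prf}
A solution pulls back to the cover. By Proposition~\ref{pairing} it yields a solution in each $a_l$ with $l\geq 1$, and Theorem~\ref{main} applies. Conversely, add the solutions given by Theorem~\ref{main} to the constant form representing $a_0$. The sum is a solution on the cover. It is invariant under the deck group by Lemma~\ref{unique}, so it descends to a solution in $a$.
\end{prf}

\begin{rmk}
When $n=1$, Theorem~\ref{main} is the K3 case of the theorem of Jacob and Yau~\cite{jy17}, and the passage from $F$ to $\chi$ is their substitution. On a surface it turns the dHYM equation into the Monge-Amp{\`e}re equation $\chi^2=\omega^2$ by pointwise algebra. For $n>1$ there is no such pointwise equivalence, and Proposition~\ref{pairing} is a global statement. Condition (3) resembles the Collins-Jacob-Yau inequality for curves, but $Z_M$, which is a positive multiple of $Q^n$, is replaced by the distinguished $n$th root $Q$.
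\end{rmk}

\subsection{Properties}

By Lemma~\ref{companion} and Theorem~\ref{main}, the solutions of any fixed phase in $(0,2n\pi)$ other than $n\pi$ are parametrized by the rays of the K{\"a}hler cone. If the K{\"a}hler cone is all of $\mathcal{C}$, as happens when $M$ has no rational curves, then every class contains a solution. Otherwise, for every angle other than $\pi$, some classes contain a solution and some do not.

\begin{exm}
Let $M$ be the Hilbert scheme of two points on a K3 surface of degree two and Picard rank one. Its Picard group has an orthogonal basis $H$, $\delta$ with $q(H)=2$ and $q(\delta)=-2$, and $xH-y\delta$ is ample exactly when $0<y<2x/3$; see Bayer and Macr{\`\i}~\cite{bm14}. Take $\omega$ in the class $2H-\delta$, and let $a=k(H-\delta)$ with $k\in\mathbb{Z}$. Then
$$Q=-6+4ki\qquad\mbox{and}\qquad|Q|\kappa=(4k^2+12)H-(4k^2+6)\delta.$$
For every $k$, the number $2\psi$ lies in the subcritical range $(\pi,3\pi)$. The line bundle with first Chern class $a$ carries a solution if and only if $|k|\leq 1$.
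\end{exm}

Jacob and Sheu~\cite{js22} showed that on the blow-up of projective space at a point, with a symmetric metric, the Collins-Jacob-Yau inequalities produce a solution with no assumption on the phase. This fails on hyperk{\"a}hler manifolds.

\begin{prp}
\label{counterexample}
There is a compact irreducible hyperk{\"a}hler manifold of complex dimension four with a class $a$ that satisfies the Collins-Jacob-Yau inequalities and contains no solution of any phase.
\end{prp}

\begin{prf}
Start with the Hilbert scheme of two points on a K3 surface containing a smooth rational curve $E$. Its second cohomology is the orthogonal sum of the K3 lattice and $\mathbb{Z}\delta$, with $q(\delta)=-2$. It contains the Lagrangian plane $E^{[2]}\cong\mathbb{CP}^2$, and a line $\ell$ in this plane satisfies
$$\int_{\ell}\xi=\frac{1}{2}q(\rho,\xi),\qquad\mbox{where }\rho:=2E-\delta\mbox{ and }q(\rho)=-10.$$
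The rational subspace $W:=\rho^{\perp}$ has signature $(3,19)$ and discriminant $-5$ modulo squares. By Voisin~\cite{voisin92}, the plane survives in all small deformations whose period $\sigma$ stays in $W\otimes\mathbb{C}$. These periods fill an open subset of the quadric $q=0$ in $\mathbb{P}(W\otimes\mathbb{C})$. Let $M$ be a very general such deformation, with any hyperk{\"a}hler metric. Then every rational quadratic form on $W$ that vanishes at $\sigma$ is a multiple of $q$. In particular, a rational linear map on $W$ that kills $\sigma$ is zero.

We claim that there is no non-zero morphism of Hodge structures $f:W\rightarrow\HH^2(B,\mathbb{Q})$ with $B$ a compact K{\"a}hler surface. If there were, $f(\sigma)$ would be a non-zero holomorphic two-form. The intersection form would then pull back to $xq$ for some rational $x>0$. So $f$ is injective, and $f(W)\otimes\mathbb{R}$ contains a $(1,1)$-class of positive square. The N{\'e}ron-Severi group of $B$ is orthogonal to $f(\sigma)$, hence to $f(W)$, and so it is negative definite by the Hodge index theorem. Thus $B$ has algebraic dimension zero, and it is a blow-up of a torus or a K3 surface~\cite{bhpv04}. As $f(W)$ has dimension $22$ and is orthogonal to the exceptional curves, $(W,xq)$ is isometric to the rational K3 lattice. But the discriminants $-5x^{22}$ and $-1$ differ modulo squares. This proves the claim.

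Applying the claim to a resolution, we see that $\sigma$ vanishes on every surface in $M$. Next suppose that $M$ contains a prime divisor. Its class is a non-zero multiple of $\rho$, so it has negative square and the divisor is uniruled~\cite{boucksom04}. A smooth K{\"a}hler model $\tilde{D}$ then has a rational quotient $p:\tilde{D}\rightarrow B$, with $B$ smooth and K{\"a}hler of dimension at most two~\cite{campana92}. The general fibre is rationally connected, so all holomorphic forms on $\tilde{D}$ come from $B$. The pull-back of $\sigma$ is non-zero, because an isotropic subspace has dimension at most two. Hence $B$ is a surface. The map $W\rightarrow\HH^2(\tilde{D},\mathbb{Q})/p^*\HH^2(B,\mathbb{Q})$ kills $\sigma$, so it is zero. Since $p^*$ is injective, we obtain a morphism that contradicts the claim.

Therefore every proper irreducible subvariety $V$ has dimension $k\leq 2$, and $W$ pulls back to zero on its resolution. Define $\phi\in(0,\pi)$ by $\int_{\ell}a=\cot\phi\int_{\ell}\omega$. Then $a-(\cot\phi)\omega$ lies in $W\otimes\mathbb{R}$, so $Z_V$ is a positive multiple of $e^{ik\phi}$.

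Now let $\kappa$ be the reflection of $\omega$ in $\rho^{\perp}$, and let $\psi=5\pi/4$. Since $q(\rho)<0$ we have $\kappa\in\mathcal{C}$, so Lemma~\ref{companion} provides a class $a$ with this angle and companion class. As $\int_{\ell}\kappa=-\int_{\ell}\omega<0$, Theorem~\ref{main} shows that $a$ contains no solution. The same inequality says that $\sin(\psi-\phi)<0$, and so $\phi<\pi/4$. Finally, $Z_M$ is a positive multiple of $e^{2i\psi}=i$. Thus $\im(Z_M\bar{Z}_V)$ is a positive multiple of $\cos k\phi$, which is positive for $k=0,1,2$.
\end{prf}

On surfaces, Datar, Mete, and Song~\cite{dms23} used the Zariski decomposition to produce singular solutions in classes with no smooth one. Lemma~\ref{two_metrics} allows us to do the same in all dimensions. Replacing $a$ by $-a$ if necessary, we may assume that $\psi<\pi$. We use three further results.
\begin{itemize}
\item A class $\xi$ containing a closed positive current has a $q$-orthogonal decomposition $P(\xi)+N(\xi)$. Here $N(\xi)$ is an effective real divisor with $q(N(\xi))\leq 0$, and $P(\xi)$ lies in the closure of the union of the K{\"a}hler cones of the hyperk{\"a}hler manifolds bimeromorphic to $M$. The function $q(P(\xi))$, extended by zero to all other $(1,1)$-classes, is continuous, as its $n$th power is proportional to the volume (Boucksom~\cite{boucksom02,boucksom04}).
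\item If $b_2(M)\geq 5$, these K{\"a}hler cones are chambers of a locally finite arrangement of hyperplanes in $\mathcal{C}$ (Amerik and Verbitsky~\cite{av15,av20}).
\item If K{\"a}hler classes tend along a path to a nef class of positive volume, their Ricci-flat forms converge locally smoothly to a K{\"a}hler form outside a proper analytic subset (Collins and Tosatti~\cite{ct15}).
\end{itemize}

\begin{prp}
Suppose that $b_2(M)\geq 5$ and that $a$ has angle $\psi<\pi$. Then for some $\tau\in(0,\psi]$, the class $a$ contains a closed current $F\geq(\cot\tau)\omega$ that is smooth and of constant phase $n\tau$ outside a proper analytic subset. If $N(\kappa)=0$ we can take $\tau=\psi$.
\end{prp}

\begin{prf}
Put $\kappa_{\tau}:=(\sin\tau)a-(\cos\tau)\omega$. The function $q(P(\kappa_{\tau}))$ is zero at $\tau=0$. At $\tau=\psi$ it equals $q(\omega)-q(N(\kappa))\geq q(\omega)$. So it takes the value $q(\omega)$ at some $\tau\in(0,\psi]$, and we can choose $\tau=\psi$ if $N(\kappa)=0$.

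The class $P(\kappa_{\tau})$ lies in $\mathcal{C}$, so by local finiteness it is nef on some bimeromorphic hyperk{\"a}hler model $M^{\prime}$. The bimeromorphic map identifies the holomorphic two-forms and preserves $q$; see~\cite{huybrechts99}. Approach $P(\kappa_{\tau})$ by K{\"a}hler classes on $M^{\prime}$ of square $q(\omega)$. Their Ricci-flat forms are compatible with $\sigma$, by the first part of Lemma~\ref{two_metrics} applied to $M^{\prime}$. A weak limit of these forms, transferred to $M$, is a closed positive current $T$ in $P(\kappa_{\tau})$. Outside a proper analytic subset, $T$ is a K{\"a}hler form compatible with $\sigma$. By the second part of Lemma~\ref{two_metrics},
$$F:=\frac{T+[N(\kappa_{\tau})]+(\cos\tau)\omega}{\sin\tau}$$
has the required properties, where the brackets denote the current of integration.
\end{prf}

\end{document}
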